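# Null controllability of the stochastic heat equation with analytic noise on bounded domains: a classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Dirichlet problem for $dy=(\Delta y+1_\omega u)\,dt+b(x)y\,dW$ on a smooth bounded domain in $\mathbb R^d$, with a single interior control and an analytic coefficient $b$. On the torus this equation is known to be null controllable. We show that on a bounded domain with $d\ge2$ it is null controllable if and only if $b$ is constant. For $d=1$ it is null controllable if and only if all odd derivatives of $b$ vanish at both endpoints. In contrast, approximate controllability and rapid stabilization hold for every analytic coefficient, on every bounded domain and from measurable control sets.

## 1. Introduction

Let $G\subset\mathbb R^d$ be bounded, open and connected. Let $(W_t)_{t\ge0}$ be a real Brownian motion with augmented natural filtration $(\mathcal F_t)$. Consider

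$$dy=(\Delta y+1_\omega u)\,dt+b\,y\,dW,\qquad y|_{\partial G}=0,\qquad y(0)=y_0\in L^2(G).\tag{1}$$

Controls are progressively measurable and satisfy $\mathbb E\int_0^T\|u\|^2dt<\infty$. Throughout, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$. Equation (1) is *null controllable at time $T$* if every $y_0$ can be steered to $y(T)=0$ almost surely.

### Known results

The question of which $b$ allow this goes back to Sîrbu–Tessitore [ST] and Barbu–Răşcanu–Tessitore [BRT].

- Tang and Zhang [TZ] proved null controllability with a second control in the diffusion. Lü [L] proved it with one control when $b$ does not depend on $x$. Lü and Zhang [LZ, §12.2] conjectured that one control always suffices.
- Lü and Wang [LW] proved null and approximate controllability for analytic $b$ **on the torus**. They point out that their argument does not apply directly to domains with boundary. The extensions by Liu–Wu [LWu] and Hernández-Santamaría–Peralta [HP] are also on the torus.
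- Huang and Liu [HL] disproved the conjecture of [LZ]. Their $b$ is a smooth or Gevrey bump function, so it is not analytic.
- On bounded domains, Barbu [B] proved stabilization under a geometric condition that limits the decay rate. Rapid stabilization is known for noise that is diagonal in the eigenbasis [HLP].

These works leave open the case of analytic $b$ on a bounded domain, even for $b(x)=x$ on an interval. We settle this case.

### New results

**Theorem 1.** *Let $\partial G$ be $C^\infty$, and let $b=b(x)$ be real analytic near $\overline G$. Let $\omega\neq\emptyset$ be open with $\overline\omega\subset G$, and let $T>0$.*

1. *If $d\ge2$, then (1) is null controllable at time $T$ if and only if $b$ is constant on $G$.*
2. *If $d=1$, then (1) is null controllable at time $T$ if and only if all odd-order derivatives of $b$ vanish at both endpoints of $G$.*

The obstruction lies at the boundary and does not require analyticity. Let $\nu$ be the outer unit normal. Consider the condition

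**(S)** At every $a\in\partial G$, the Taylor series of $b$ is invariant under reflection in the tangent hyperplane at $a$.

**Theorem 2.** *Let $G$ and $\omega$ be as in Theorem 1. Let $b\in C^\infty(\overline G)$ be of some Gevrey class near $\overline\omega$.*

- (a) *If (S) fails, some Dirichlet eigenfunction cannot be steered to zero at any time.*
- (b) *If $\partial_\nu b\not\equiv0$ and $G\setminus\overline\omega$ is connected, then every $y_0$ that can be steered to zero vanishes on $G\setminus\overline\omega$.*

**Corollary.** *Let $\partial G$ be $C^\infty$ and $0\le k\le\infty$. The set of $b\in C^k(\overline G)$ for which (1) is null controllable for some $T$ and some $\omega\Subset G$ is meagre.*

For the positive results we replace $1_\omega$ by $1_Q$, where $Q\subset(0,\infty)\times G$ is measurable.

**Theorem 3.** *Let $G$ be any bounded connected open set. Let $b=b(t,x)$ be progressively measurable, and assume that for some deterministic $\beta,R>0$,*

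$$|\nabla_x^kb|\le\beta\,k!\,R^{-k}\quad\text{on }G,\qquad k\ge0.\tag{2}$$

- (a) *Let $Q=(0,\infty)\times\omega$ with $\omega$ measurable and $|\omega|>0$. For every $\Lambda>0$ there is a bounded operator $F$ on $L^2(G)$ such that $u=Fy$ gives $\mathbb E\|y(t)\|^2\le C_\Lambda e^{-\Lambda t}\|y_0\|^2$.*
- (b) *Suppose $|Q\cap((s,T)\times G)|>0$ for every $s<T$. Then, for every $y_0$, the reachable states at time $T$ are dense in $L^2(\mathcal F_T;L^2(G))$.*
- (c) *Suppose $Q\supset E\times(G\setminus K)$, where $K\subset G$ is compact and $E\subset(0,T)$ has positive measure. Then (1) is null controllable at time $T$.*

Part (c) shows that the hypothesis $\overline\omega\subset G$ cannot be dropped from Theorem 1. We do not classify null controllability for control regions that touch only part of $\partial G$.

### Method and credit

We start from the scheme of Xiao and Zhang [XZ] for the Ginzburg–Landau equation, which builds on [CN] and [X]. They slice the control set, prove a quantitative Lyapunov estimate on one time interval, and iterate over shrinking intervals. They also obtain a negative result from a shielding estimate: in time $\tau$, a control has an effect of size at most $e^{-c/\tau}$ at positive distance.

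Theorem 3 follows this scheme. We replace the spectral projector, which is incompatible with multiplication by $b$, by the Riesz map of a truncated analytic norm. On the torus, analytic energy estimates appear in [LW] and graded Fourier weights in [HP].

For Theorem 2 we iterate a *lower* bound and compare it with the shielding estimate. Testing against products of Gaussian variables, on steps of length about $1/(j\log j)$, is due to Huang and Liu [HL]. Their proof uses positivity and the vanishing of $b$ near $\omega$, and neither is available here. Instead we use Wiener integrals with many vanishing moments. These erase the effect of the control and retain a boundary layer. A monotone Rayleigh quotient, as in the Agmon–Nirenberg log-convexity method, then shows that the layer never disappears.

**Notation.** Let $A=-\Delta$ with Dirichlet conditions, let $P_t=e^{-tA}$, and let $(\lambda_i,\varphi_i)$ be its orthonormal eigenpairs. In Sections 2–4, $\partial G$ is smooth, $b=b(x)\in C^\infty(\overline G)$, and $\mathsf d=\operatorname{dist}(\cdot,\partial G)$.

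## 2. The boundary operator

Let
$$\mathscr D=\bigcap_kD(A^k)=\{g\in C^\infty(\overline G):\Delta^ig|_{\partial G}=0\text{ for all }i\ge0\}.$$
Define differential operators by $B_0=b$ and $B_{k+1}=\Delta B_k-B_k\Delta$. By induction,

$$B_kg(x)=(\Delta_x+2\nabla_x\cdot\nabla_z)^k\,[b(x)g(z)]\big|_{z=x}.\tag{3}$$

So $B_k$ has order at most $k$, and its symbol of order $k$ is a nonzero constant multiple of $(\xi\cdot\nabla)^kb(x)$.

**Lemma 1.** *If $B_kg|_{\partial G}=0$ for all $k$ and all $g\in\mathscr D$, then (S) holds.*

*Proof.* In boundary normal coordinates, $\Delta=\partial_{\mathsf d}^2+h\,\partial_{\mathsf d}+\Delta'$, with $h$ smooth and $\Delta'$ tangential of order two. Eliminating $\partial_{\mathsf d}^2$ repeatedly, we write
$$B_k=\sum_i(S_i+S_i'\partial_{\mathsf d})\Delta^i,$$
where $S_i$ and $S_i'$ are tangential, of orders at most $k-2i$ and $k-2i-1$.

The traces of $g,\partial_{\mathsf d}g,\Delta g,\partial_{\mathsf d}\Delta g,\dots$ are related to the normal derivatives of $g$ by a triangular system with unit diagonal. By Borel's lemma they can be prescribed arbitrarily. In particular, the traces of $\partial_{\mathsf d}\Delta^ig$ are arbitrary for $g\in\mathscr D$.

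The hypothesis therefore forces every $S_i'$ to vanish on $\partial G$. So at a boundary point $a$, the symbol of order $k$ has the form $\sum_is_i(\xi')|\xi|^{2i}$, where $\xi'$ is the tangential part of $\xi$. Hence $(\xi\cdot\nabla)^kb(a)$ is even in $\xi\cdot\nu$ for every $k$. This is (S). ∎

**Lemma 2.** *If $d\ge2$, $b$ is analytic near $\overline G$, and (S) holds, then $b$ is constant on $G$.*

*Proof.* Take a point of $\partial G$ farthest from the origin. On a small boundary patch $\Sigma$ around it, the second fundamental form is nondegenerate. For $a\in\Sigma$, let
$$\mathcal R_ax=x-2((x-a)\cdot\nu(a))\,\nu(a).$$
By (S) and analyticity, $b\circ\mathcal R_a=b$ on a ball $B(a,r)$, with $r$ independent of $a$.

Differentiate this identity along a curve in $\Sigma$. We have $\dot a\cdot\nu=0$, and $e=\dot\nu$ can be any tangent vector. With $z=\mathcal R_ax$, we obtain
$$((z-a)\cdot e)\,\big(\nu\cdot\nabla b(z)\big)=((z-a)\cdot\nu)\,\big(e\cdot\nabla b(z)\big).$$
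So $\nabla b(z)$ is parallel to $z-a$ when $(z-a)\cdot\nu\ne0$, and then on all of $B(a,r)$ by continuity.

Apply this to two nearby points $a\ne a'$ of $\Sigma$. On $B(a,r)\cap B(a',r)$, the gradient vanishes off the line through $a$ and $a'$. Since $d\ge2$ and $b$ is analytic, $b$ is constant on $G$. ∎

In Sections 3 and 4 we assume the hypotheses of Theorem 2, and that (S) fails. By Lemma 1 there is a least integer $m\ge1$ such that
$$\Gamma g:=B_mg|_{\partial G}$$
does not vanish identically on $\mathscr D$. Put
$$L_\tau=\Gamma P_\tau:L^2(G)\to L^2(\partial G).$$
By elliptic regularity and Sobolev embedding, there is $p\ge1$ such that, for small $\tau$ and all $t\ge\tau/2$,

$$\|L_\tau f\|+\|B_mP_\tau f\|_{C^2(\overline G)}+\|B_mAP_tf\|\le\tau^{-p}\|f\|.\tag{4}$$

## 3. A filter that sees only the boundary

For small $\tau>0$, put $n=\lceil1/\tau\rceil$ and $\varepsilon=\tau^N$. The large constant $N$ is fixed in Lemmas 3 and 5.

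Let $\ell$ be the Legendre polynomial of degree $n$ on $[0,1]$, normalized in $L^2(0,1)$. It is orthogonal to all polynomials of lower degree, and

$$\ell(0)=|\ell(1)|=\max|\ell|=\sqrt{2n+1},\qquad |\ell'|\le2n^2\ell(0).\tag{5}$$

The last bound is Markov's inequality. Let $\kappa(r)=\varepsilon^{-1/2}\ell(r/\varepsilon)1_{[0,\varepsilon]}(r)$, so that $\|\kappa\|_{L^2}=1$ and $\|\kappa\|_{L^1}\le1$. Define
$$M_\tau=\int_0^\varepsilon\kappa(r)\,P_r\,b\,P_{\tau-r}\,dr .$$

Let $\phi=\operatorname{dist}(\cdot,\omega)$. Shielding takes the form of Davies' inequality

$$\|e^{\mu\phi}P_tf\|\le e^{\mu^2t}\|e^{\mu\phi}f\|,\qquad\mu\ge0,\tag{6}$$

which follows by differentiating the square of the left side. Fix $r_0>0$ and $s>1$ such that $\{\phi\le4r_0\}$ is a compact subset of $G$ near which $b$ is Gevrey of order $s$.

**Lemma 3.** *If $N\ge2s+4$, then for small $\tau$,*
$$\|M_\tau f\|\le Ce^{-c/\tau}\|f\|+C\|1_{\{\phi\ge r_0\}}f\|.$$

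*Proof.* Since $\|M_\tau\|\le\|b\|_\infty$, we may assume that $f$ vanishes on $\{\phi\ge r_0\}$. Let $\chi$ be a Gevrey cutoff of order $s$, equal to $1$ on $\{\phi\le2r_0\}$ and supported in $K=\{\phi\le3r_0\}$. By (6), the part $(1-\chi)b$ of $b$ contributes at most $Ce^{-r_0^2/(4\tau)}\|f\|$.

For the remaining part, let $\Phi(r)=P_r\,\chi b\,P_{\tau-r}f$. Since $\chi b$ has compact support,
$$\Phi^{(n)}(r)=P_r\widetilde B_nP_{\tau-r}f,$$
where $\widetilde B_n$ is given by (3) with $\chi b$ in place of $b$.

For sets $U\subset U'$ with $\operatorname{dist}(U,\partial U')\ge r_0/n$, Caccioppoli's inequality gives
$$\|\nabla g\|_{L^2(U)}\le C\big(n\|g\|_{L^2(U')}+\|\Delta g\|_{L^2(U')}\big).$$
Iterating, every derivative of $g$ of order at most $n$ is bounded in $L^2(K)$ by $(Cn)^n\max_{i\le n}\|\Delta^ig\|$. For $g=P_{\tau-r}f$ with $r\le\varepsilon$, this is at most $(Cn^2/\tau)^n\|f\|$.

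The derivatives of $\chi b$ of order at most $2n$ are bounded by $(Cn^{2s})^n$. Therefore $\|\Phi^{(n)}(r)\|\le(C\tau^{-2s-3})^n\|f\|$. Since $\kappa$ annihilates the Taylor polynomial of $\Phi$ of degree $n-1$,
$$\Big\|\int\kappa\,\Phi\,dr\Big\|\le(C\varepsilon\tau^{-2s-3})^n\|f\|\le e^{-1/\tau}\|f\|.\qquad∎$$

Next we need the first boundary term of the classical heat content expansion [BG], with a uniform remainder.

**Lemma 4.** *For $w\in C^2(\overline G)$ and $0<t\le1$,*
$$\langle P_tw,w\rangle=\|w\|^2-\frac{2\sqrt t}{\sqrt\pi}\int_{\partial G}w^2+O\big(t^{3/4}\|w\|_{C^2}^2\big).$$

*Proof.* Let $\chi$ be a cutoff equal to $1$ near $\partial G$ and supported in a collar where $\mathsf d$ is smooth. Put $q=\operatorname{erfc}(\mathsf d/(2\sqrt t))$ and $Z=w-\chi wq-P_tw$. Then $Z$ has zero initial and boundary values.

We have $(\partial_t-\Delta)q=-(\Delta\mathsf d)\,\partial_{\mathsf d}q$, and $\partial_{\mathsf d}q$ has $L^2$ norm $O(t^{-1/4})$ on the collar. Hence $\|(\partial_t-\Delta)Z\|\le Ct^{-1/4}\|w\|_{C^2}$. Duhamel's formula gives $\|Z(t)\|\le Ct^{3/4}\|w\|_{C^2}$. Finally, in normal coordinates,
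$$\int_G\chi w^2q=\frac{2\sqrt t}{\sqrt\pi}\int_{\partial G}w^2+O\big(t\|w\|_{C^1}^2\big).\qquad∎$$

**Lemma 5.** *If $N\ge4(6p+4m+10)$, there is $N_1>0$ such that, for small $\tau$,*
$$M_\tau^*M_\tau=c_\tau\,(L_\tau^*L_\tau+R_\tau),\qquad c_\tau\ge\tau^{N_1},\qquad\|R_\tau\|\le\tau^{4p+4}.$$

*Proof.* Let $\Phi(r)=P_r\,b\,P_{\tau-r}f$. By minimality of $m$, we have $B_kP_{\tau-r}f\in D(A)$ for $k<m$. So we may differentiate $m$ times, which gives $\Phi^{(m)}(r)=P_rB_mP_{\tau-r}f$.

Let $\tilde\ell$ be the $m$-fold primitive of $\ell$ from $0$. For $n>m$, the first $m+1$ primitives of $\ell$ vanish at both $0$ and $1$. In particular $\int_0^1\tilde\ell=0$. Also $|\tilde\ell|\le1$.

Put $w=B_mP_\tau f$. Integrating by parts $m$ times and using (4), we get
$$M_\tau f=(-1)^m\varepsilon^{m+1/2}\Big(\int_0^1\tilde\ell(r)P_{\varepsilon r}w\,dr+O(\varepsilon\tau^{-p}\|f\|)\Big).$$
The squared norm of the integral equals $\iint\tilde\ell(r)\tilde\ell(r')\langle P_{\varepsilon(r+r')}w,w\rangle\,dr\,dr'$. Apply Lemma 4. The term $\|w\|^2$ drops out because $\int\tilde\ell=0$, and $w|_{\partial G}=L_\tau f$. Thus

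$$\|M_\tau f\|^2=\varepsilon^{2m+3/2}\Big(\sigma\|L_\tau f\|^2+O\big(\varepsilon^{1/4}\tau^{-2p}\|f\|^2\big)\Big),\tag{7}$$

where
$$\sigma=-\frac2{\sqrt\pi}\iint\tilde\ell(r)\tilde\ell(r')\sqrt{r+r'}\,dr\,dr'.$$

To bound $\sigma$ from below, let $H(\lambda)=\int_0^1\ell(r)e^{-\lambda r}dr$. The corresponding transform of $\tilde\ell$ is $\lambda^{-m}H(\lambda)$. The formula $\sqrt t=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-\lambda t})\lambda^{-3/2}d\lambda$ gives
$$\sigma=\frac1\pi\int_0^\infty H(\lambda)^2\lambda^{-2m-3/2}\,d\lambda .$$
One integration by parts and (5) give
$$\lambda H(\lambda)\ge\ell(0)\big(1-e^{-\lambda}-2n^2/\lambda\big)\ge\tfrac12\qquad\text{for }\lambda\ge8n^2.$$
Hence $\sigma\ge c\,n^{-4m-5}$.

Take $c_\tau=\sigma\varepsilon^{2m+3/2}$. The operator $R_\tau$ is self-adjoint, so (7) gives $\|R_\tau\|\le C\tau^{N/4-2p-4m-5}\le\tau^{4p+4}$ for small $\tau$. ∎

## 4. Proof of Theorem 2

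**Proposition 6.** *Suppose $y$ solves (1) and $y(T)=0$ almost surely. Let $0\le s_0<T$. If $L_\tau\,\mathbb Ey(s_0)\to h$ in $L^2(\partial G)$ as $\tau\to0$, then $h=0$.*

*Proof.* Extend $y$ and $u$ by zero after $T$. They still solve (1). Constants $C$ below may depend on $u$ and $h$, but not on the indices $j$ and $J$.

**Step 1: one interval.** Let $\eta$ be $\mathcal F_t$-measurable with $\mathbb E\eta^2=1$. Let $\xi=\int_t^{t+\tau}k(r)\,dW_r$, with $k$ deterministic of $L^2$ norm one. Then $\mathbb E(\eta\xi)^2=1$. The mild form of (1) and the Itô isometry give, for $r\ge t$,
$$\mathbb E[\eta y(r)]=P_{r-t}\,\mathbb E[\eta y(t)]+\int_t^rP_{r-r'}1_\omega\mathbb E[\eta u(r')]\,dr',$$
and
$$\mathbb E[\eta\xi\, y(t+\tau)]=\int_t^{t+\tau}P_{t+\tau-r}\Big(k(r)\,b\,\mathbb E[\eta y(r)]+1_\omega\mathbb E[\eta\xi u(r)]\Big)dr .$$

Substitute the first identity into the second. For $k(r)=\kappa(t+\tau-r)$, the operator acting on $\mathbb E[\eta y(t)]$ is $M_\tau$. For $k(r)=\kappa(r-t)$, it is $M_\tau^*$.

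Use these two choices on two consecutive intervals of length $\tau$. We obtain an $\mathcal F_{t+2\tau}$-measurable $\eta'$ with $\mathbb E\eta'^2=1$ and

$$\mathbb E[\eta'y(t+2\tau)]=M_\tau^*M_\tau\,\mathbb E[\eta y(t)]+e.\tag{8}$$

Here $e$ collects the terms containing $u$, so $e=0$ if $t\ge T$.

Each term of $e$ starts from a function supported in $\overline\omega$. It then applies at most two multiplications by $b$, and the heat flow for total time at most $2\tau$. By (6), $\|e^{\mu\phi}e\|\le Ce^{2\mu^2\tau}$ for all $\mu\ge0$. Thus
$$\|e\|\le C,\qquad\|1_{\{\phi\ge r_0\}}e\|\le Ce^{-r_0^2/(8\tau)}.$$
By Lemma 3, there is $c_0>0$ such that

$$\|M_{\tau'}e\|\le Ce^{-c_0/\tau'}\qquad\text{for }\tau/2\le\tau'\le\tau.\tag{9}$$

**Step 2: shrinking intervals.** Let $J$ be large. For $j\ge J$, put
$$\tau_j=\frac{c_0}{(2N_1+1)\,j\log j},\qquad t_J=s_0,\qquad t_{j+1}=t_j+2\tau_j .$$
Then $t_j\to\infty$, while $\sum\tau_j^2<\infty$. Also $\tau_j\ge j^{-2}$ and $\tau_j/2\le\tau_{j+1}\le\tau_j$. Write $M_j,L_j,c_j$ for the objects with parameter $\tau_j$.

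Starting from $\eta_J=1$ and $e_J=0$, formula (8) defines vectors $Y_j=\mathbb E[\eta_jy(t_j)]$ with
$$Y_{j+1}=M_j^*M_jY_j+e_{j+1}.$$
Set
$$x_j=\frac{Y_j-e_j}{c_J\cdots c_{j-1}},\qquad h_j=L_jx_j .$$
Then $x_J=\mathbb Ey(s_0)$. Since $t_j\to\infty$,

$$h_j=0\quad\text{for all sufficiently large }j.\tag{10}$$

We have $c_J\cdots c_j\ge j^{-2N_1j}$, and (9) gives $\|M_je_j\|\le Cj^{-(2N_1+1)j}$. So Lemma 5 yields

$$x_{j+1}=L_j^*h_j+r_j,\qquad\|r_j\|\le\tau_j^{4p+4}\|x_j\|+Cj^{-j}.\tag{11}$$

**Step 3: a monotone quotient.** The operator $\mathcal T_j=L_{j+1}L_j^*$ on $L^2(\partial G)$ is given by
$$\mathcal T_jg=\sum_ie^{-(\tau_j+\tau_{j+1})\lambda_i}\langle g,\Gamma\varphi_i\rangle\,\Gamma\varphi_i .$$
So it is self-adjoint, $0\le\mathcal T_j\le\mathcal T_{j+1}$, and $\|\mathcal T_j\|\le C\tau_j^{-2p}$.

Let $q_j(g)=\langle\mathcal T_jg,g\rangle/\|g\|^2$. Whenever the vectors involved are nonzero,

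$$q_j(\mathcal T_jg)\ge q_j(g),\qquad|q_j(g')-q_j(g)|\le4\|\mathcal T_j\|\,\frac{\|g'-g\|}{\|g\|}.\tag{12}$$

The first inequality follows from the log-convexity of $k\mapsto\langle\mathcal T_j^kg,g\rangle$.

Suppose $h\ne0$. Since $h$ lies in the closed span of the $\Gamma\varphi_i$, we have $\langle h,\Gamma\varphi_i\rangle\ne0$ for some $i$. Moreover $h_J\to h$ as $J\to\infty$. So there is $\theta\in(0,1)$, independent of $J$, such that $q_J(h_J)\ge2\theta$ and $\|h_J\|\ge\theta$ for all large $J$.

We claim that if $J$ is large enough, then for all $j\ge J$,

$$q_j(h_j)\ge2\theta-\sum_{i=J}^{j-1}\tau_i^2\ge\theta,\qquad\|h_j\|\ge(\theta/2)^j,\qquad\|x_j\|\le\tau_j^{-p-1}\|h_j\|.\tag{13}$$

This holds for $j=J$. Assume it holds for some $j$. By (11), $\|r_j\|\le2\tau_j^{3p+3}\|h_j\|$. Put $g=\mathcal T_jh_j$. Then $\|g\|\ge\theta\|h_j\|$, and
$$\|h_{j+1}-g\|=\|L_{j+1}r_j\|\le C\tau_j^{2p+3}\|g\|.$$
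Hence $\|h_{j+1}\|\ge\frac\theta2\|h_j\|$. It follows that
$$\|x_{j+1}\|\le2\tau_j^{-p}\|h_j\|\le\tau_{j+1}^{-p-1}\|h_{j+1}\|.$$
Finally, by (12),
$$q_{j+1}(h_{j+1})\ge q_j(h_{j+1})\ge q_j(g)-C\tau_j^3\ge q_j(h_j)-\tau_j^2 .$$
This proves (13), which contradicts (10). ∎

**Proof of Theorem 2(a).** Eigenfunction expansions of elements of $\mathscr D$ converge in $C^\infty(\overline G)$. So $\Gamma\varphi_i\ne0$ for some $i$. Since $L_\tau\varphi_i\to\Gamma\varphi_i$, Proposition 6 with $s_0=0$ shows that $\varphi_i$ cannot be steered to zero. ∎

**Proof of Theorem 2(b).** Here $m=1$ and $\Gamma g=2\,\partial_\nu b\,\partial_\nu g$. Suppose $y(T)=0$, and let $v=\mathbb Ey$.

Fix $0<s_0<T$, and continue $v$ after $s_0$ by the free heat flow. The resulting function solves the homogeneous heat equation outside $\overline\omega$ and vanishes on $\partial G$. So it is smooth up to $\partial G$ at positive times. Hence $L_\tau v(s_0)\to2\,\partial_\nu b\,\partial_\nu v(s_0)$.

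By Proposition 6, $v$ has zero Cauchy data on $(0,T)\times\{\partial_\nu b\ne0\}$. Its extension by zero across this part of the boundary solves the heat equation, so it is analytic in $x$. Thus $v(t)=0$ on the connected set $G\setminus\overline\omega$. Now let $t\to0$. ∎

**Proof of the Corollary.** Let $\mathcal C_n$ be the set of $b$ for which $\varphi_1$ can be steered to zero at time $n$ by a control of norm at most $n$ supported in $\{\mathsf d\ge1/n\}$. Every coefficient in the statement belongs to some $\mathcal C_n$.

Each $\mathcal C_n$ is closed. Indeed, this set of controls is weakly compact, and $y(n)$ is a continuous affine function of $u$. Moreover $y(n)$ is continuous in $b\in L^\infty$, uniformly over bounded sets of controls.

By Hopf's lemma, $\partial_\nu\varphi_1$ vanishes nowhere. So by Proposition 6, $\mathcal C_n$ contains no polynomial with $\partial_\nu b\not\equiv0$. Such polynomials are dense, so $\mathcal C_n$ is nowhere dense. ∎

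## 5. Proof of Theorem 3

In this section $G$ is any bounded domain and $b$ satisfies (2). The auxiliary notation of Sections 2–4 is no longer in force.

### 5.1 The Lyapunov function

Let $\rho=\min(1,\operatorname{dist}(\cdot,\partial G))$ and $0<\delta\le\min(1/4,R/2)$. Write $\nabla^kf$ for the full tensor of derivatives of order $k$. Put
$$a_k(f)=\frac{\delta^k}{k!}\|\rho^k\nabla^kf\|,\qquad d_k(f)=\frac{\delta^k}{k!}\|\rho^k\nabla^{k+1}f\|,$$
$$\|f\|_n^2=\sum_{k=0}^na_k(f)^2,\qquad D_n(f)=\sum_{k=0}^nd_k(f)^2.$$
Since $k\,a_k\le\delta\,d_{k-1}$,

$$\sum_{k\le n}k^2a_k(f)^2\le\delta^2D_n(f).\tag{14}$$

The space $X_n=\{f\in H^n_{\rm loc}(G):\|f\|_n<\infty\}$ is a Hilbert space, densely embedded in $L^2(G)$. Define $\Pi_n:L^2(G)\to X_n$ by $(\Pi_ny,g)_n=\langle y,g\rangle$ for all $g\in X_n$. Set
$$V_n(y)=\langle y,\Pi_ny\rangle=\|\Pi_ny\|_n^2=\sup_{g\in X_n}\big(2\langle y,g\rangle-\|g\|_n^2\big).$$
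This is the square of the dual norm, and $V_{n+1}(y)\le V_n(y)\le\|y\|^2$.

Leibniz' rule and (2) give $a_k(bg)\le\beta\sum_{i\le k}2^{-i}a_{k-i}(g)$. Hence $\|bg\|_n\le2\beta\|g\|_n$. By duality,

$$V_n(by)\le C_0V_n(y),\qquad C_0=4\beta^2,\tag{15}$$

uniformly in $n$ and $\delta$.

**Lemma 7.** *If $y\in D(A)$ and $f=\Pi_ny$, then $f\in H_0^1(G)\cap H^{n+1}_{\rm loc}(G)$ and $D_n(f)\le2\langle Ay,f\rangle$.*

*Proof.* For $h>0$, let $v=(1+hA)^{-1}f\in H^1_0\cap H^{n+2}_{\rm loc}$. First replace $\rho$ by $(\rho-\eta)_+$ in the terms with $k\ge1$, where $\eta>0$. This weight is 1-Lipschitz and has compact support. Integration by parts gives
$$(-\Delta v,v)_n\ge\sum_{k=0}^nd_k(v)^2-2\delta\sum_{k=1}^nd_k(v)\,d_{k-1}(v)\ge\tfrac12D_n(v).$$
Pairing $v-h\Delta v=f$ with $v$, we get
$$\|v\|_n^2+hD_n(v)\le\|f\|_n^2.$$
Letting $\eta\to0$ gives the same inequality with the weight $\rho$. Therefore
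$$h\langle Ay,v\rangle=\langle y,f-v\rangle=(f,f-v)_n\ge\tfrac12\big(\|f\|_n^2-\|v\|_n^2\big)\ge\tfrac h2D_n(v).$$
Divide by $h$ and let $h\to0$. Since $v\to f$ in $L^2$, weak lower semicontinuity finishes the proof. ∎

### 5.2 A substitute for the spectral inequality

We use the following result [AEWZ, Theorem 4]. Suppose $|\partial^\alpha g|\le M|\alpha|!\,(cr)^{-|\alpha|}$ on a ball $B_{2r}$ for all $\alpha$, where $0<c\le1$. Let $S\subset B_r$ have positive measure. Then
$$\sup_{B_r}|g|\le C\Big(\frac1{|S|}\int_S|g|\Big)^\theta M^{1-\theta}.$$
The constants $C$ and $\theta\in(0,1)$ depend only on $d$, $c$ and a lower bound for $|S|/|B_r|$.

**Lemma 8.** *Fix $\delta$. For all $\gamma>0$ and $\lambda\ge1$ there is $n$ such that*

$$\lambda\|f\|_n^2\le D_n(f)+\lambda4^n\|f\|^2_{L^2(\omega)}\tag{16}$$

*for every $f\in X_n\cap H_0^1\cap H^{n+1}_{\rm loc}$ and every measurable $\omega\subset G$ with $|\omega|\ge\gamma$. If $\omega=G\setminus K$ with $K\subset G$ compact, there is $c>0$ such that (16) holds with $\lambda=cn^2$ for all large $n$.*

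*Proof.* Assume $\|f\|_n=1$ and $n\ge4d$.

*Local estimate.* Let $B_x=B(x,\varrho\rho(x))$ and $B_x^*=B(x,\rho(x)/2)$, where $\varrho=\varrho(d,\delta)$ is small. Let $m_x$ be the norm $\|f\|_n$ with all integrals restricted to $B_x^*$. We claim that for $k\le n/2$ and $S\subset B_x$ of positive measure,

$$\frac1{k!}\|\rho^k\nabla^kf\|_{L^2(B_x)}\le C^{k+1}\big(\|f\|_{L^2(S)}+2^{-n}m_x\big)^\theta m_x^{1-\theta}.\tag{17}$$

Here $C$ and $\theta$ depend only on $d$, $\delta$ and a lower bound for $|S|/|B_x|$.

Rescale so that $x=0$, $\rho(x)=1$ and $m_x=1$. Sobolev embedding gives $|\nabla^kf|\le C_1^{k+1}k!$ on $B_{1/2}$ for $k\le n-d$, with $C_1\ge1$. Take $\varrho=(4C_1)^{-4}$, and let $g$ be the Taylor polynomial of $f$ at $0$ of degree $n-d-1$. Then $|g|\le2C_1$ on the complex ball of radius $8\varrho$. For $k\le n/2$, Taylor's formula gives
$$|\nabla^k(f-g)|\le(2C_1)^n\varrho^{n/4}k!\le2^{-n}k!\qquad\text{on }B_\varrho .$$

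The quoted theorem gives $\sup_{B_{2\varrho}}|g|\le C\|g\|_{L^2(S)}^\theta$. The two-constants theorem, applied in one variable at a time, extends this bound to a fixed complex neighbourhood of $\overline{B_\varrho}$, with a smaller $\theta$. Cauchy's estimates now prove (17).

*Global estimates.* By Vitali's lemma, cover $G$ by balls $B_{x_i}$ such that the concentric balls of one fifth the radius are disjoint. Since $\rho$ is 1-Lipschitz, the balls $B^*_{x_i}$ have bounded overlap. Take $S=B_{x_i}$ in (17), square, and sum using Hölder's inequality. This gives

$$a_k(f)\le C^{k+1}\big(\|f\|+2^{-n}\big)^\theta,\qquad k\le n/2.\tag{18}$$

Now let $K\subset G$ be compact. Choose finitely many balls $B_x$ whose union is connected, contains $K$, and misses at most measure $\gamma/2$ of $G$. The set $\omega$ fills a fixed proportion of one of these balls. Apply (17) with $k=0$ in that ball, and then along chains of overlapping balls. Uniformly in $\omega$, we obtain

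$$\|f\|_{L^2(K)}\le C_K\big(\|f\|_{L^2(\omega)}+2^{-n}\big)^{\theta_K},\qquad\theta_K\in(0,1).\tag{19}$$

*Conclusion.* Let $l=\lceil\sqrt\lambda\rceil$ and $n\ge2l$. If (16) fails, then $D_n(f)\le\lambda$ and $\|f\|_{L^2(\omega)}\le2^{-n}$. By (14), $\sum_{l<k\le n}a_k^2\le1/2$, so $\sum_{k\le l}a_k^2\ge1/2$. Now (18) and (19) give

$$e^{-C_2\sqrt\lambda}\le\|f\|+2^{-n}\le\|f\|_{L^2(G\setminus K)}+C_K'2^{-\theta_Kn},\tag{20}$$

where $C_2$ does not depend on $K$, $n$ or $\lambda$.

Since $f\in H_0^1$ and $\|\nabla f\|^2\le\lambda$, the Sobolev and Hölder inequalities give $\|f\|_{L^2(G\setminus K)}\le C|G\setminus K|^{\sigma}\sqrt\lambda$ for some $\sigma>0$. So (20) is false if we choose first $K$ and then $n$ large enough.

If $\omega=G\setminus K$, we use this $K$ in (20). The first term on the right is then at most $2^{-n}$. So (20) is false for $\lambda=cn^2$, with $c$ small and $n$ large. ∎

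### 5.3 The feedback

Write $Q_t=\{x:(t,x)\in Q\}$. Let $E$ be a measurable set of times such that (16) holds with $\omega=Q_t$ for all $t\in E$. Use the feedback
$$u(t)=-\mu\,1_E(t)\,\Pi_ny(t),\qquad\mu=\lambda4^n .$$

By (2), $b$ is a bounded multiplier of $H_0^1(G)$. So for square-integrable initial data with values in $H_0^1$, the solution is square integrable with values in $D(A)$. With $f=\Pi_ny$, Itô's formula gives
$$\frac d{dt}\mathbb EV_n(y)=\mathbb E\Big[-2\langle Ay,f\rangle-2\mu1_E\|f\|^2_{L^2(Q_t)}+V_n(by)\Big].$$
By (15), Lemma 7 and (16),

$$\frac d{dt}\mathbb EV_n(y)+\mu^{-1}\mathbb E\|1_{Q_t}u\|^2\le\big(C_0-\lambda1_E(t)\big)\,\mathbb EV_n(y).\tag{21}$$

The integrated estimates below extend to $L^2$ data by density.

**Proof of (a).** Take $E=(0,\infty)$ and $\lambda=\Lambda+C_0+1$. Then (21) gives $\mathbb EV_n(y(t))\le e^{-\Lambda t}\|y_0\|^2$.

Note that $\|u\|^2\le\mu^2V_n(y)$. Since $H^1_0\subset L^2$ is compact and $V_n^{1/2}$ is a continuous norm on $L^2$, Ehrling's lemma gives
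$$\frac d{dt}\mathbb E\|y\|^2\le\mathbb E\big[-2\|\nabla y\|^2+(1+\beta^2)\|y\|^2+\mu^2V_n(y)\big]\le-\lambda\,\mathbb E\|y\|^2+C\,\mathbb EV_n(y).$$
Gronwall's lemma finishes the proof. ∎

**Proof of (b).** Fix a target $y_T$. Let $\bar y$ be the uncontrolled solution on $[s_0,T]$ with $\bar y(s_0)=\mathbb E[y_T\mid\mathcal F_{s_0}]$. As $s_0\uparrow T$, we have $\bar y(T)\to y_T$ in mean square. So it suffices to fix $s_0$, take $u=0$ before $s_0$, and make $z=y-\bar y$ arbitrarily small at time $T$. The process $z$ solves the same controlled equation.

By Fubini's theorem, there are small $\delta,\gamma>0$ such that
$$E=\{t\in(s_0,T-\delta^2):|Q_t|\ge\gamma\}$$
has positive measure. Given $\lambda$, choose $n$ by Lemma 8 and apply the feedback to $z$. By (21),
$$\mathbb EV_n(z(T-\delta^2))\le e^{C_0T-\lambda|E|}\,\mathbb E\|z(s_0)\|^2.$$

On $[T-\delta^2,T)$ take $u=0$. Let $V_{n,t}$ be the function $V_n$ with $\delta$ replaced by $\sqrt{T-t}$, and use the same parameter in $a_k$, $D_n$ and $f=\Pi_nz$. Differentiating the relation that defines $\Pi_n$ and using (14), we get
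$$(\partial_tV_{n,t})(z)=\frac1{T-t}\sum_{k\le n}k\,a_k(f)^2\le D_n(f).$$
By Lemma 7, this term is absorbed by the dissipation in Itô's formula. Hence
$$\frac d{dt}\mathbb EV_{n,t}(z)\le C_0\,\mathbb EV_{n,t}(z).$$

Testing the supremum that defines $V_{n,t}$ with $g\in C_c^\infty(G)$ shows that $\liminf_{t\uparrow T}V_{n,t}(z(t))\ge\|z(T)\|^2$ almost surely. By Fatou's lemma,
$$\mathbb E\|z(T)\|^2\le e^{2C_0T-\lambda|E|}\,\mathbb E\|z(s_0)\|^2 .$$
Since $\lambda$ is arbitrary, (b) follows. ∎

**Proof of (c).** Let $t_*\in(0,T)$ be a density point of $E$. For small $r>0$, the times $t_j=t_*-r2^{-j}$ are positive and satisfy
$$|E\cap(t_j,t_{j+1})|\ge r2^{-j-2}\qquad\text{for all }j\ge0.$$
Take $u=0$ outside $(t_0,t_*)$. On $(t_j,t_{j+1})$ use the feedback with
$$n_j=4^jn_0,\qquad\lambda_j=cn_j^2,\qquad\mu_j=\lambda_j4^{n_j}.$$
Lemma 8 allows this choice when $n_0$ is large.

Let $v_j=\mathbb EV_{n_j}(y(t_j))$. Since $V_n$ decreases with $n$, inequality (21) gives
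$$v_{j+1}\le\exp\big(C_0(t_{j+1}-t_j)-c'8^j\big)\,v_j .$$
Hence $v_j\le Ce^{-c'8^{j-1}}\|y_0\|^2$.

By (21) again, the control energy on $(t_j,t_{j+1})$ is at most $C\mu_jv_j$. This is summable because $\mu_j\le e^{C4^j}$. So the control is admissible, and $y$ is mean-square continuous at $t_*$.

For every polynomial $g$ we have $\sup_n\|g\|_n<\infty$. Thus $\mathbb E\langle y(t_j),g\rangle^2\le C_gv_j\to0$. Polynomials are dense in $L^2(G)$, so $y(t_*)=0$. Therefore $y(T)=0$. ∎

## 6. Proof of Theorem 1

*Necessity.* By Theorem 2(a), null controllability implies (S). For $d\ge2$, Lemma 2 shows that $b$ is constant. For $d=1$, (S) says exactly that all odd derivatives vanish at the endpoints.

*Sufficiency for constant $b$.* This case is known [L]. One multiplies a null-controlled solution of the heat equation [LR], and its control, by $e^{bW_t-b^2t/2}$.

*Sufficiency for $d=1$.* Let $G=(0,L)$ and $[x_1,x_2]\subset\omega$, with $x_1<x_2$. By hypothesis, $b(|x|)$ is analytic on $[-x_2,x_2]$. Apply Theorem 3(c) on $(-x_2,x_2)$, with this coefficient, the odd extension of $y_0$, and the control region $\{x_1<|x|<x_2\}$.

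Taking odd parts gives a solution $y^{(1)}$ on $(0,x_2)$. It has initial value $y_0$, vanishes at $x=0$ and at $t=T$, and has control supported in $[x_1,x_2]$. Reflection at $x=L$ gives a similar solution $y^{(2)}$ on $(x_1,L)$.

Let $\chi$ be smooth, equal to $1$ near $[0,x_1]$ and to $0$ near $[x_2,L]$. Put
$$y=\chi y^{(1)}+(1-\chi)y^{(2)}.$$
Multiplication by $\chi$ commutes with the noise. The commutators with $\Delta$ are adapted, square integrable and supported in $\omega$, so they can be included in the control. Hence $y$ solves (1) with an admissible control, and $y(T)=0$. ∎
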